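\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\gC}{\mathfrak C}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{A Weyl law for purely imaginary resonances}
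\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In odd dimension $n\geq3$, the Laplacian outside an obstacle has infinitely many resonances on the imaginary axis. Lax and Phillips proved in 1969 that, for a star-shaped obstacle, the number of those of modulus at most $\sigma$ lies between two multiples of $\sigma^{n-1}$. Their two constants agree only for a ball. We prove an asymptotic formula for every centrally symmetric convex obstacle. Its coefficient is a Monge--Amp\`ere capacity on the complexified sphere, and it is not proportional to the surface area. The same formula holds for a class of potentials whose sign is arbitrary away from the edge of their support. For other obstacles we sharpen the bounds of Lax and Phillips.
\end{abstract}

\maketitle

\section{Purely imaginary resonances in odd dimensions}

Let $n\geq3$ be odd and put $d=n-1$. An \emph{obstacle} $\cO\subset\R^n$ is the closure of a non-empty bounded open set with Lipschitz boundary, such that $\R^n\setminus\cO$ is connected. We denote by $P$ either $-\Delta$ in $L^2(\R^n\setminus\cO)$, with the Dirichlet or the Neumann condition, or $-\Delta+V$ in $L^2(\R^n)$, with $V$ real, bounded and compactly supported.

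The resolvent $(P-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from $\Im\lambda>0$ to $\C$, and its poles are the \emph{resonances} of $P$ (see \cite{DZ}). A resonance $-i\tau$ with $\tau>0$ gives an outgoing wave $e^{-\tau t}u(x)$ which decays without oscillating. In quantum mechanics it is called an antibound state. We study the counting function
\begin{equation}\label{defN}
\cN(\sigma):=\#\{\text{resonances }-i\tau\text{ of }P:\ 0<\tau\leq\sigma\},
\end{equation}
where multiplicities are taken into account.

This function was investigated by Lax and Phillips \cite{LP}. They showed that if a smooth obstacle contains a ball of radius $r_1$, then
\begin{equation}\label{LP1}
\liminf_{\sigma\to\infty}\frac{\cN(\sigma)}{\sigma^{d}}\geq\frac1{d!}\Big(\frac{r_1}{\gamma_0}\Big)^{d},
\qquad \gamma_0:=\max_{s>0}\frac{s}{\cosh s}=0.6627\ldots,
\end{equation}
and that if it is star-shaped and lies in a ball of radius $r_2$, then
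\begin{equation}\label{LP2}
\limsup_{\sigma\to\infty}\frac{\cN(\sigma)}{\sigma^{d}}\leq\frac1{d!}\Big(\frac{r_2}{\gamma_0}\Big)^{d}.
\end{equation}
Robin conditions were treated in \cite{Be}. Lower bounds of order $\sigma^d$ for potentials of one sign are given in \cite{LP,Va}. The estimate \eqref{LP1} is also the source of the known lower bound on the number of all resonances of a general obstacle in odd dimensions (see the account in \cite{Ch}).

Asymptotic results exist for other counting functions. The total number of resonances is known for balls and for certain radial potentials \cite{Zw,St}, and generic potentials attain the maximal density \cite{Cu}. For strictly convex obstacles with pinched curvature, the resonances in bands near the real axis obey a Weyl law of order $d$ whose coefficient is a multiple of the area of $\partial\cO$ \cite{SZ}.

The bounds \eqref{LP1} and \eqref{LP2} leave two questions open. Does $\sigma^{-d}\cN(\sigma)$ converge? If so, which geometric quantity is the limit? To our knowledge the answer was not known for any obstacle other than a ball. We answer both questions for all centrally symmetric convex obstacles, smooth or not, and for a class of potentials of variable sign. For the remaining obstacles we improve \eqref{LP1} and \eqref{LP2}, but we do not prove convergence.

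Our strategy is the one used by Bruneau and Miranda \cite{BM} for the eigenvalues of the Landau--Dirac operator. A monotone index reduces the count to a Toeplitz operator. Terms of the wrong sign are absorbed by a positive term which encircles them, an idea originating in \cite{PR}. Complex analysis then produces a capacity, as in \cite{FP}. In our setting the Landau eigenspace is replaced by the space of solutions of $\Delta u=\sigma^2u$. The use of the scattering matrix on the imaginary axis, and its monotonicity with respect to the obstacle, are due to \cite{LP}.

The main new step is the spectral analysis of the resulting Toeplitz operator, which does not act on holomorphic functions. We transfer it to a complex quadric by a quantitative form of the fundamental principle of Ehrenpreis \cite{Eh}, and apply there the volume asymptotics of Berman and Boucksom \cite{BB}. Related uses of pluripotential theory for spaces of holomorphic functions can be found in \cite{Ni,CM,Fi}.

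\section{Results}

\subsection{A capacity on the complex sphere}
Let $\Sp$ be the unit sphere of $\R^n$ and let
$$\Sigma:=\{\zeta\in\C^n:\ \zeta_1^2+\dots+\zeta_n^2=1\},$$
a complex manifold of dimension $d$. Every $\zeta\in\Sigma$ has the form $\omega\cosh s+i\omega'\sinh s$, with orthogonal $\omega,\omega'\in\Sp$ and a unique $s=s(\zeta)\geq0$. Thus $\Sp=\{s=0\}$. We set $D_r:=\{s\leq r\}$.

The point $\zeta$ lies on the periodic curve $w\mapsto\omega\cos w+\omega'\sin w$, along which $s=|\Im w|$. Hence the three circles theorem shows, for $\psi$ plurisubharmonic (psh) on $\Sigma$, that
\begin{equation}\label{three}
\psi\leq t\text{ on }\Sp,\quad \psi\leq\beta\text{ on }\{s=r\}
\quad\Longrightarrow\quad \psi\leq t+(\beta-t)\frac sr\ \text{ on }D_r.
\end{equation}

A \emph{symmetric body} is a compact convex set $K=-K\subset\R^n$ with non-empty interior. We write $a$ and $b$ for its inradius and circumradius, and put
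$$H_K(z):=\max_{x\in K}\,x\cdot\Re z,\qquad z\in\C^n.$$
This function is psh and $b$-Lipschitz, and $a\cosh s\leq H_K\leq b\cosh s$ on $\Sigma$. Define
\begin{equation}\label{defpsi}
\psi_K:=\sup\{\psi\text{ psh on }\Sigma:\ \psi\leq H_K\text{ on }\Sigma,\ \psi\leq0\text{ on }\Sp\}.
\end{equation}
By \eqref{three}, $\psi_K\leq2bs$ on $D_1$, so the upper regularization of $\psi_K$ is itself a competitor in \eqref{defpsi}. Therefore $\psi_K$ is psh and $0\leq\psi_K\leq H_K$. Its Monge--Amp\`ere measure is defined by \cite{BT}, and we set
\begin{equation}\label{defC}
\gC(K):=\frac1{2\,d!}\int_{\Sp}(dd^c\psi_K)^d,\qquad dd^c=\frac i\pi\partial\overline\partial .
\end{equation}

\subsection{Admissible potentials}
For $x$ in a symmetric body $K$, let $\delta(x):=\dist(x,\partial K)$.

\begin{defi}\label{adm}
A real $V\in L^\infty(\R^n)$ is \emph{admissible for $K$} if it vanishes outside $K$ and
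$$V(x)=p(x)\,W(\delta(x))\quad\text{for a.e. }x\in K\text{ with }\delta(x)<\delta_0,$$
where $\delta_0>0$, $p$ is a real Lipschitz function without zeros on $K$, and $W:(0,\delta_0]\to(0,\infty)$ is non-decreasing.
\end{defi}

Nothing but boundedness is required on the set $\{\delta\geq\delta_0\}$, which is encircled by the boundary layer. Every real Lipschitz function on $K$ without zeros on $\partial K$ is admissible. Potentials vanishing to infinite order on $\partial K$ are obtained with $W(\delta)=e^{-1/\delta}$.

\subsection{Main results}

\begin{theorem}\label{thm1}
Let $K$ be a symmetric body and let $P$ be the Dirichlet or the Neumann Laplacian in $\R^n\setminus K$. Then
\begin{equation}\label{weyl}
\cN(\sigma)=\gC(K)\,\sigma^{n-1}+o(\sigma^{n-1}),\qquad\sigma\to\infty.
\end{equation}
\end{theorem}

For potentials, the leading term depends on the support alone.

\begin{theorem}\label{thm2}
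If $V$ is admissible for the symmetric body $K$, then \eqref{weyl} holds for $P=-\Delta+V$.
\end{theorem}

An obstacle is \emph{star-shaped with respect to a ball} if it contains every segment joining one of its points to a point of that ball.

\begin{theorem}\label{thm3}
Let $P$ be the Dirichlet or the Neumann Laplacian outside an obstacle $\cO$, and let $K_1,K_2$ be symmetric bodies. If $\cO$ contains a translate of $K_1$, then
$$\liminf_{\sigma\to\infty}\sigma^{-d}\cN(\sigma)\geq\gC(K_1).$$
If $\cO$ is star-shaped with respect to a ball and lies in a translate of $K_2$, then
$$\limsup_{\sigma\to\infty}\sigma^{-d}\cN(\sigma)\leq\gC(K_2).$$
\end{theorem}

The next statement shows that $\gC(K)>0$, and that balls $K_1,K_2$ give back the constants of Lax and Phillips.

\begin{proposition}\label{propC}
{\rm(i)} $\gC$ is monotone under inclusion, and $\gC(tK)=t^d\gC(K)$ for $t>0$.

{\rm(ii)} If $K$ is the ball of radius $a$, then $\gC(K)=(a/\gamma_0)^d/d!$.

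{\rm(iii)} Let $n=3$ and let $K_\rho$ be the closed $\rho$-neighbourhood of the segment $[-1,1]\times\{0\}\times\{0\}$. There is $c>0$ such that $\gC(K_\rho)\geq c/|\ln\rho|$ for $0<\rho\leq1/2$.
\end{proposition}

\begin{remark}
The order $\sigma^{n-1}$ and the analogy with \cite{SZ} suggest that $\gC(K)$ should be a multiple of the area of $\partial K$. By (iii) it is not even bounded by such a multiple, since $\partial K_\rho$ has area $O(\rho)$. For this obstacle the right-hand side of \eqref{LP1} is only of order $\rho^2$.
\end{remark}

\begin{remark}
In Theorem \ref{thm1}, convexity is needed for the Paley--Wiener theorem in Lemma \ref{lemdbar}. Symmetry makes the Toeplitz operator commute with the antipodal map. We expect $\sigma^{-d}\cN(\sigma)$ to converge for every obstacle which is star-shaped with respect to a ball, but this remains open.
\end{remark}

\section{Proof of the main results}

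For $f\in L^2(\Sp)$ put
$$\cE f(x):=\int_\Sp e^{x\cdot\omega}f(\omega)\,d\omega,\qquad \cR f(\omega):=f(-\omega).$$
We use two standard facts about the scattering matrix $S(\lambda)$, see \cite[Sections 3.7 and 4.4]{DZ}. They apply to Lipschitz obstacles, which satisfy the black box assumptions by Rellich's theorem. Let $\sigma>0$ be such that $-\sigma^2$ lies below the spectrum of $P$.

First, $S-I$ is holomorphic near $i\sigma$ with values in the trace class of $L^2(\Sp)$, and the multiplicity of the resonance $-i\sigma$ is the order of vanishing of $\det S$ at $i\sigma$.

Second, let $u_0(x)=\cE f(\sigma x)$. Let $u$ solve $(P+\sigma^2)u=0$, with the boundary condition if there is one, and with $u-u_0\in H^1$. In the obstacle case extend $u$ by zero. Then $(\Delta-\sigma^2)u$ is a compactly supported distribution, and the usual formula for the scattering amplitude reads
\begin{equation}\label{S}
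\begin{gathered}
S(i\sigma)=I+(-1)^{(n-3)/2}\,T(\sigma)\cR,\\
\langle T(\sigma)f,f\rangle=c_n\sigma^{n-2}\big((\Delta-\sigma^2)u\big)(\overline{u_0}),\qquad c_n=\tfrac12(2\pi)^{1-n}.
\end{gathered}
\end{equation}

\subsection{Reduction to Toeplitz operators}
For a symmetric body $K$, define the Toeplitz operator $B_K(\sigma)$ in $L^2(\Sp)$ by
$$\langle B_K(\sigma)f,f\rangle:=\int_{\sigma K}|\cE f|^2dx.$$
It increases with $K$ and $\sigma$, and commutes with $\cR$. For $0<t<t'$, the distance from $t\sigma K$ to the complement of $t'\sigma K$ is at least $(t'-t)a\sigma$. Since $\Delta\cE f=\cE f$, Lemma \ref{lemenc}(i) of the Appendix gives
\begin{equation}\label{gain}
\int_{t\sigma K}\big(|\cE f|^2+|\nabla\cE f|^2\big)\leq C_{t,t'}\,\sigma^{-2}\langle B_K(t'\sigma)f,f\rangle .
\end{equation}

\begin{proposition}\label{propred}
Let $P$ be as in Theorem \ref{thm2} or Theorem \ref{thm3}. For a suitable sign and some $\sigma_0>0$, the operator $A(\sigma):=\pm T(\sigma)$ is non-negative for $\sigma\geq\sigma_0$ and has the following properties.

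{\rm(a)} Let $0<t<1<t'$. For large $\sigma$,
$$A(\sigma)\geq B_{K_1}(t\sigma)\ \text{ if }K_1\subset\cO,\qquad A(\sigma)\leq B_{K_2}(t'\sigma)\ \text{ if }\cO\subset K_2.$$
For a potential, both inequalities hold with $K_1=K_2=K$.

{\rm(b)} For a potential, and for an obstacle which is star-shaped with respect to a ball centred at $0$, there is $c>0$ such that
\begin{equation}\label{mono}
A(\sigma+h)\geq(1+ch^2)A(\sigma),\qquad\sigma\geq\sigma_0,\quad0\leq h\leq1.
\end{equation}
\end{proposition}

\begin{proof}[Proof for obstacles]
The substitution $y=\sigma x$ replaces the pair $(\sigma,\cO)$ by $(1,\sigma\cO)$ and leaves $T$ unchanged. We work in these variables, so that $u_0=\cE f$, and put $\Omega=\R^n\setminus\sigma\cO$.

For the Dirichlet condition let $\cX=H^1(\R^n)$ and $Y^0=u_0$. For the Neumann condition let $\cX$ be the space of vector fields with $\|Y\|_\cX^2=\int(|Y|^2+|\dv Y|^2)<\infty$, and $Y^0=\nabla u_0$. In both cases an integration by parts gives
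\begin{equation}\label{EL}
\langle Y^0,Z\rangle_\cX=0\quad\text{for all compactly supported }Z\in\cX.
\end{equation}
Taking $A=T$ in the first case and $A=-T$ in the second, we claim that
\begin{equation}\label{var}
\langle A(\sigma)f,f\rangle=c_n\min\{\|Y\|_\cX^2:\ Y=Y^0\text{ a.e. on }\sigma\cO\}.
\end{equation}
Fix $\chi\in C_0^\infty(\R^n;\R)$ equal to $1$ near $\sigma\cO$.

In the Dirichlet case, $Y_\sigma:=u_0-u$ belongs to $\cX$ and solves $\Delta Y_\sigma=Y_\sigma$ in $\Omega$. It is therefore orthogonal to the elements of $\cX$ vanishing on $\sigma\cO$, so it is the minimizer. Moreover
$$((\Delta-1)u)(\overline{u_0})=\langle Y_\sigma,\chi u_0\rangle_\cX=\|Y_\sigma\|_\cX^2.$$

In the Neumann case, the boundary problem says that $\dv(1_\Omega\nabla u)=1_\Omega u$. Hence $Y_\sigma:=\nabla u_0-1_\Omega\nabla u$ belongs to $\cX$. Let $v\in H^1(\R^n)$ extend $(u_0-u)|_\Omega$. If $Z\in\cX$ vanishes on $\sigma\cO$, then $\langle Y_\sigma,Z\rangle_\cX=\int(\nabla v\cdot\overline Z+v\dv\overline Z)=0$, so $Y_\sigma$ is the minimizer. By \eqref{EL},
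\begin{align*}
\|Y_\sigma\|_\cX^2=\langle Y_\sigma,\nabla(\chi u_0)\rangle_\cX
&=-\int_\Omega\big(\nabla u\cdot\nabla(\chi\overline{u_0})+u\,\Delta(\chi\overline{u_0})\big)\\
&=-\int_\Omega u\,(\Delta-1)(\chi\overline{u_0}).
\end{align*}
This proves \eqref{var}.

If $K_1\subset\cO$, then \eqref{var} gives $A(\sigma)\geq c_nB_{K_1}(\sigma)$, and \eqref{gain} yields the first inequality in (a). For the second, take $1<t''<t'$ and a cut-off $\chi$ equal to $1$ on $\sigma K_2$, supported in $t''\sigma K_2$, with $|\chi|,|\nabla\chi|\leq1$. Insert $Y=\chi Y^0$ in \eqref{var} and apply \eqref{gain}.

Now let $\cO$ be star-shaped with respect to $B(0,r)$, and let $0<h\leq1$. Then $\sigma\cO+B(0,hr)\subset(\sigma+h)\cO$. So there is a Lipschitz $\chi$, equal to $1$ on $\sigma\cO$ and supported in the interior of $(\sigma+h)\cO$, whose norm as a multiplier of $\cX$ is at most $C/h$. We have $\langle Y_\sigma,(1-\chi)Y_\sigma\rangle_\cX=0$ by minimality, and $\langle Y_{\sigma+h},\chi Y_\sigma\rangle_\cX=0$ by \eqref{EL}. Consequently
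$$\|Y_\sigma\|_\cX^2=\langle Y_\sigma-Y_{\sigma+h},\chi Y_\sigma\rangle_\cX\leq\frac Ch\,\|Y_{\sigma+h}-Y_\sigma\|_\cX\|Y_\sigma\|_\cX .$$
The difference $Y_{\sigma+h}-Y_\sigma$ vanishes on $\sigma\cO$, hence is orthogonal to $Y_\sigma$. Thus $\|Y_{\sigma+h}\|_\cX^2\geq(1+h^2/C^2)\|Y_\sigma\|_\cX^2$, which is (b).
\end{proof}

\begin{proof}[Proof for potentials]
We may assume $\delta_0\leq a/2$. Let $\pm$ be the sign of $p$. Put $w=W(\min(\delta,\delta_0))$ in the interior of $K$ and $w=0$ elsewhere. Then
$$\pm V=|p|\,w+V_1,$$
where $V_1$ is bounded and supported in $K_0=\{\delta\geq\delta_0\}$. Let $Q=\int w|u|^2$. Below, $\sigma$ is large and the constants do not depend on $\sigma$ or $f$.

Since $|V|\leq Cw$ and $u_0-u=(-\Delta+\sigma^2)^{-1}Vu$, we have, with $L^2$ norms,
\begin{equation}\label{born}
\|Vu\|+\sigma^2\|u-u_0\|+\sigma\|\nabla(u-u_0)\|\leq CQ^{1/2}.
\end{equation}
The set $K_0$ is encircled by the layer $\{\delta_0/2\leq\delta\leq\delta_0\}$, on which $w\geq W(\delta_0/2)>0$. Lemma \ref{lemenc}(i), with $\nabla\chi$ supported in this layer, gives
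\begin{equation}\label{absorb}
\int_{K_0}\big(|\nabla u|^2+\sigma^2|u|^2\big)\leq CQ.
\end{equation}
By \eqref{S}, $\langle A(\sigma)f,f\rangle=c_n\sigma^{n-2}\alpha(\sigma)$, where
$$\alpha(\sigma)=\pm\int Vu\,\overline{u_0}=\pm\Big(\int V|u_0|^2-\langle(P+\sigma^2)^{-1}Vu_0,Vu_0\rangle\Big).$$
From \eqref{born} and \eqref{absorb},
$$\alpha(\sigma)=\int|p|\,w|u|^2+O(\sigma^{-2})Q\asymp Q\asymp\int w|u_0|^2.$$
The function $w$ is bounded, and it is bounded below on $t''K$ for $t<t''<1$. Hence
$$c\,\sigma^{-2}B_K(t''\sigma)\leq A(\sigma)\leq C\sigma^{-2}B_K(\sigma),$$
and two applications of \eqref{gain} give (a).

Next, $\sigma\partial_\sigma u_0=x\cdot\nabla u_0$. Differentiating the second expression for $\alpha$, and using \eqref{born} and \eqref{absorb} again, we find
\begin{align*}
\sigma\alpha'(\sigma)&=\pm\Big(2\Re\int Vu\;x\cdot\nabla\overline{u_0}+2\sigma^2\|u-u_0\|^2\Big)\\
&=\int|p|\,w\;x\cdot\nabla|u|^2+O(\sigma^{-1})Q.
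\end{align*}
For $0<r<W(\delta_0)$, the set $G=\{w>r\}$ is convex and contains the open ball $B(0,a/2)$. So its outer normal $\nu$ satisfies $x\cdot\nu\geq a/2$, and Lemma \ref{lemenc}(ii) gives
$$\int_G|p|\,x\cdot\nabla|u|^2=\int_{\partial G}|p|\,(x\cdot\nu)|u|^2-\int_G\dv(|p|x)\,|u|^2\geq(c\sigma-C)\int_G|u|^2,$$
uniformly in $r$. Integrating in $r$ we obtain $\alpha'\geq c'\alpha$ with $c'>0$. This implies (b).
\end{proof}

\subsection{Eigenvalue distribution for the operators $B_K(\sigma)$}
Let $n_K^+(\sigma)$ and $n_K^-(\sigma)$ be the numbers of eigenvalues in $[1,\infty)$ of the restrictions of $B_K(\sigma)$ to even and to odd functions.

\begin{proposition}\label{propB}
For every symmetric body $K$, $\ \lim_{\sigma\to\infty}\sigma^{-d}n_K^\pm(\sigma)=\gC(K)$.
\end{proposition}

We first truncate the problem. Write $H=H_K$. Fix $R\geq2$ so large that
$$\varepsilon:=\frac{2b}{a\cosh(R-1)}\leq1,$$
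and fix an integer $M\geq2be^{R+1}$. The psh function $\eta:=\varepsilon H-2b$ satisfies
\begin{equation}\label{eta}
\eta\geq0\ \text{ on }\{s\geq R-1\},\qquad H+\eta\leq0\ \text{ on }\Sp.
\end{equation}
In what follows $k$ is a large integer, and constants may depend on $K$, $R$ and $M$. For $F$ holomorphic on $\Sigma$, put
$$\|F\|_k:=\max_{D_R}|F|e^{-kH}.$$
Let $\cP_k=\cP_k^+\oplus\cP_k^-$ be the space of restrictions to $\Sigma$ of the polynomials of degree at most $Mk$, split according to parity. On $\Sp$ it is spanned by the spherical harmonics of degree at most $Mk$. Thus $\dim\cP_k=O(k^d)$, and
\begin{equation}\label{BMk}
\max_\Sp|F|\leq Ck^{d/2}\|F\|_{L^2(\Sp)},\qquad F\in\cP_k.
\end{equation}

The closure of $\Sigma$ in $\C\mathbb P^n$ is a smooth quadric, and $\cP_k$ is the space of sections over it of the $Mk$-th power of the hyperplane bundle. In this setting Theorems A and B of \cite{BB} take the following form.

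\begin{theorem}[\cite{BB}]\label{thmBB}
Let $E\subset\Sigma$ be compact with non-empty interior, and let $\varphi,\xi\in C(E;\R)$. Let $\Psi$ be the upper regularization of
$$\sup\{\psi\text{ psh on }\Sigma:\ \psi-Ms\text{ bounded above},\ \psi\leq\varphi\text{ on }E\},$$
and let $\cB_k(t)=\{F\in\cP_k:|F|\leq e^{k(\varphi+t\xi)}\text{ on }E\}$. Then $(dd^c\Psi)^d$ is carried by $E$, the limit
$$\Gamma(t)=\lim_{k\to\infty}\frac1{2k^{d+1}}\ln\frac{\vol\cB_k(t)}{\vol\cB_k(0)}$$
exists for all real $t$, and $\Gamma$ is differentiable at $0$ with $\Gamma'(0)=\frac1{d!}\int\xi\,(dd^c\Psi)^d$.
\end{theorem}

We apply it with $s_1=a/(4b)$ and $E=\Sp\cup\{s_1\leq s\leq R\}$. We take $(\varphi,\xi)=(0,1)$ on $\Sp$ and $(\varphi,\xi)=(H,0)$ on $E\setminus\Sp$. Denote the corresponding envelope by $\Psi_R$, and put
$$\gC_R:=\frac1{2\,d!}\int_\Sp(dd^c\Psi_R)^d .$$
The gap in $E$ is harmless. Indeed, $|t|+2bs\leq a\leq H$ for $|t|\leq a/2$ and $s\leq s_1$. So for such $t$ and for psh $\psi$, \eqref{three} with $r=1$ shows that
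\begin{equation}\label{gap}
\psi\leq\varphi+t\xi\ \text{ on }E\quad\Longrightarrow\quad\psi\leq H\ \text{ on }D_R.
\end{equation}

\begin{lemma}\label{lemcap}
$\gC_R\to\gC(K)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Consider the function equal to $\max(\psi_K,M(s-R))$ for $s<R+1$ and to $M(s-R)$ elsewhere. The function $s$ is psh, because
\begin{equation}\label{spsh}
s(\zeta)=\max\{\ln|\zeta\cdot(e-ie')|:\ e,e'\in\Sp,\ e\perp e'\}.
\end{equation}
As $M>b\cosh(R+1)$, the glued function is psh. It is a competitor for $\Psi_R$, so $\psi_K\leq\Psi_R$ on $D_R$.

Conversely, let $\psi$ be a competitor for $\Psi_R$. By \eqref{eta} and \eqref{gap}, the function equal to $\max(\psi,H+\eta)$ for $s<R$ and to $H+\eta$ elsewhere is psh. It is at most $(1+\varepsilon)H$ on $\Sigma$ and at most $0$ on $\Sp$. Therefore
$$\psi_K\leq\Psi_R\leq(1+\varepsilon)\psi_K\quad\text{on }\{s<R\}.$$
Since $\varepsilon\to0$ as $R\to\infty$, we get $\Psi_R\to\psi_K$ locally uniformly. The Monge--Amp\`ere measures then converge weakly \cite{BT}. They all vanish on the fixed open set $\{0<s<s_1\}$, so their masses on $\Sp$ converge.
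\end{proof}

For $\kappa\in\R$, let $m_k^\pm(\kappa)$ be the largest dimension of a subspace of $\cP_k^\pm$ on which $\|F\|_{L^2(\Sp)}\geq k^\kappa\|F\|_k$. As in \cite{CM}, we read this number off the volume of the intersection of two balls.

\begin{lemma}\label{lemcount}
For every $\kappa$, $\ \lim_{k\to\infty}k^{-d}m_k^\pm(\kappa)=\gC_R$.
\end{lemma}

\begin{proof}
By John's theorem, $\|\cdot\|_k$ agrees up to factors $k^{O(1)}$ with a Hermitian norm $|\cdot|_k$ on $\cP_k$. Since $H$ is even, averaging makes $|\cdot|_k$ invariant under $\zeta\mapsto-\zeta$. Choose a basis $(F_j)$ of functions of definite parity which is orthonormal for $|\cdot|_k$ and orthogonal in $L^2(\Sp)$. Write $\|F_j\|_{L^2(\Sp)}=e^{k\tau_j}$ and $\ell_k(t)=\#\{j:\tau_j\geq t\}$.

For $|t|\leq a/2$, \eqref{gap} shows that $\cB_k(t)$ is the unit ball of the norm
$$\max\big(\|F\|_k,\ e^{-kt}\max_\Sp|F|\big).$$
For $F=\sum c_jF_j$, \eqref{BMk} shows that this norm equals $(\sum|c_j|^2e^{2k(\tau_j-t)_+})^{1/2}$ up to factors $k^{O(1)}$. Hence
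$$\ln\frac{\vol\cB_k(t)}{\vol\cB_k(0)}=2k\int_0^t\ell_k(r)\,dr+O(k^d\ln k),$$
and $k^{-d}\int_0^t\ell_k\to\Gamma(t)$. If $t_k\to0$ and $0<h<a/4$, then for large $k$
$$\int_h^{2h}\ell_k\leq h\,\ell_k(t_k)\leq\int_{-2h}^{-h}\ell_k .$$
Letting $k\to\infty$ and then $h\to0$, we obtain $k^{-d}\ell_k(t_k)\to\Gamma'(0)=2\gC_R$. Taking $t_k=(\kappa\pm C)k^{-1}\ln k$ and using the min-max principle gives
\begin{equation}\label{sum}
m_k^+(\kappa)+m_k^-(\kappa)=(2\gC_R+o(1))k^d\quad\text{for every }\kappa.
\end{equation}

It remains to compare the two parities. By Bernstein's inequality on great circles, $|F|\geq\frac12\max_\Sp|F|$ on some spherical cap of radius $1/(2Mk)$. Such a cap contains a point where $|\omega_1|\geq c/k$. Thus
$$\max_\Sp|\zeta_1F|\geq\frac ck\max_\Sp|F|,\qquad\|\zeta_1F\|_k\leq e^R\|F\|_k.$$
Multiplication by $\zeta_1$ maps a subspace of $\cP_k^\pm$ of codimension $O(k^{d-1})$ into $\cP_k^\mp$. With \eqref{BMk} we get $m_k^\pm(\kappa)\leq m_k^\mp(\kappa-C)+O(k^{d-1})$. Trivially $m_k^\pm(\kappa)\leq m_k^\pm(\kappa-C)$ as well. Adding these and using \eqref{sum}, we find $\limsup k^{-d}m_k^\pm(\kappa)\leq\gC_R$ for both signs. The lemma follows from \eqref{sum}.
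\end{proof}

Let $\cL g(z):=\int e^{x\cdot z}g(x)\,dx$. The last lemma shows that holomorphic functions of the appropriate growth on $D_R$ are close, on $\Sp$, to Laplace transforms of functions supported near $kK$.\begin{lemma}\label{lemdbar}
For large $k$ there is a linear map $F\mapsto g_F$, from the holomorphic functions on $\Sigma$ to $L^2((1+3\varepsilon)kK)$, such that
$$\|g_F\|_{L^2}+\|\cL g_F-F\|_{L^2(\Sp)}\leq k^{n+4}\|F\|_k.$$
\end{lemma}

\begin{proof}
Assume $\|F\|_k\leq1$. Let $q(z)=z_1^2+\dots+z_n^2-1$ and $\Pi(z)=z/\sqrt{1+q(z)}$. Then $(\Pi,q)$ is a biholomorphism from $\{|q|<1/2\}\subset\C^n$ onto the product of $\Sigma$ and a disc. Choose $\theta\in C_0^\infty(\{s<R\})$ equal to $1$ on $D_{R-1}$, and $\chi\in C_0^\infty(\C)$ equal to $1$ on the unit disc. Put
$$F_0(z):=\chi(kq(z))\,(\theta F)(\Pi(z)).$$
The support of $F_0$ lies in a fixed compact set, and $|z-\Pi(z)|\leq C/k$ on that support. Therefore $|F_0|\leq Ce^{kH}$ and $|\overline\partial F_0|\leq Cke^{kH}$.

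Set $\Lambda:=|q|^2+e^{2k\eta}$, so that $\ln\Lambda$ is psh on $\C^n$. On the support of $\overline\partial F_0$, either $|q|\geq1/k$ or $s(\Pi(z))\geq R-1$. By \eqref{eta}, $\Lambda\geq ck^{-2}$ in both cases. H\"ormander's theorem \cite[Theorem 4.4.2]{Ho1}, with the psh weight $2kH+2\ln\Lambda$, provides a solution of $\overline\partial U=\overline\partial F_0$ with
\begin{equation}\label{horm}
\int_{\C^n}\frac{|U|^2e^{-2kH}}{\Lambda^2(1+|z|^2)^2}\leq\int_{\C^n}\frac{|\overline\partial F_0|^2e^{-2kH}}{\Lambda^2}\leq Ck^6 .
\end{equation}
We take the solution which minimizes the left-hand side. It depends linearly on $F$.

The function $G=F_0-U$ is entire, and $\Lambda\leq C(1+|z|)^4e^{2k\varepsilon H}$. The mean value inequality on balls of radius $1/k$ gives
\begin{equation}\label{PW}
|G(z)|\leq Ck^{n+3}(1+|z|)^6e^{(1+2\varepsilon)kH(z)},\qquad z\in\C^n.
\end{equation}

Now fix $\omega\in\Sp$ and let $r=e^{k\eta(\omega)}$. By \eqref{eta}, $re^{kH(\omega)}\leq1$, so $r<1/k$ for large $k$. In the coordinates $(\Pi,q)$, consider the product of a coordinate polydisc of radius $1/k$ about $\omega$ with the disc $|q|\leq r$. Its volume is of order $k^{-2d}r^2$. On it $F_0=F\circ\Pi$, so $U$ is holomorphic, and $\Lambda\leq Cr^2$. The mean value inequality and \eqref{horm} give
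\begin{equation}\label{err}
|G(\omega)-F(\omega)|^2=|U(\omega)|^2\leq Ck^{2d}r^{-2}\cdot r^4e^{2kH(\omega)}k^6\leq Ck^{2d+6}.
\end{equation}

By \eqref{PW} and the Paley--Wiener--Schwartz theorem \cite[Theorem 7.3.1]{Ho2}, $G=\cL g_0$ for a distribution $g_0$ supported in $(1+2\varepsilon)kK$. Fix a radial $\varrho\in C_0^\infty(\R^n)$ with $\cL\varrho=1$ on $\Sp$, and put $g_F=g_0*\varrho$. For large $k$ this function is supported in $(1+3\varepsilon)kK$, and $\cL g_F=G$ on $\Sp$. Plancherel's theorem and \eqref{PW} on $i\R^n$ give $\|g_F\|_{L^2}\leq Ck^{n+3}$. Together with \eqref{err}, this proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{propB}}
If $\cL$ is viewed as an operator from $L^2(\sigma K)$ to $L^2(\Sp)$, then $B_K(\sigma)=\cL\cL^*$. Hence $n_K^\pm(\sigma)$ is the largest dimension of a space of even, respectively odd, functions $g\in L^2(\sigma K)$ on which $\|\cL g\|_{L^2(\Sp)}\geq\|g\|$.

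Consider such a space for $\sigma=k$. Let $F_g\in\cP_k^\pm$ be the restriction to $\Sigma$ of the Taylor polynomial of degree $Mk$ of $\cL g$ at the origin. For $x\in kK$ and $\zeta\in D_R$ we have $|x\cdot\zeta|\leq kbe^R$, so $|x\cdot\zeta|^j/j!\leq2^{-j}$ for $j>Mk$. Thus on $D_R$
$$|\cL g|\leq Ck^{n/2}e^{kH}\|g\|,\qquad|\cL g-F_g|\leq Ck^{n/2}2^{-Mk}\|g\|.$$
For large $k$ it follows that $\|F_g\|_{L^2(\Sp)}\geq\frac12\|g\|\geq k^{-n}\|F_g\|_k$. In particular $g\mapsto F_g$ is injective, and
\begin{equation}\label{up}
n_K^\pm(k)\leq m_k^\pm(-n).
\end{equation}

Conversely, suppose that $F\neq0$ is holomorphic on $\Sigma$ and $\|F\|_{L^2(\Sp)}\geq k^{n+5}\|F\|_k$. By Lemma \ref{lemdbar},
\begin{equation}\label{transfer}
\|\cL g_F\|_{L^2(\Sp)}>\|g_F\|.
\end{equation}
If $F$ is even or odd, the estimate of that lemma, and hence \eqref{transfer}, persists when $g_F$ is replaced by its part of the same parity. Therefore
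\begin{equation}\label{low}
n_K^\pm((1+3\varepsilon)k)\geq m_k^\pm(n+5).
\end{equation}
Since $n_K^\pm$ is non-decreasing, \eqref{up}, \eqref{low} and Lemma \ref{lemcount} give
$$(1+3\varepsilon)^{-d}\gC_R\leq\liminf_{\sigma\to\infty}\frac{n_K^\pm(\sigma)}{\sigma^d}\leq\limsup_{\sigma\to\infty}\frac{n_K^\pm(\sigma)}{\sigma^d}\leq\gC_R.$$
We let $R\to\infty$ and use Lemma \ref{lemcap}.\qed

\subsection{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}
By \eqref{S}, $\det S(i\sigma)=\det(I+JA(\sigma))$, where $J$ is one of the operators $\pm\cR$. Let $\Xi$ be the index associated with $J$ in the Appendix. Lemma \ref{lemind}(ii) gives
\begin{equation}\label{NXi}
\cN(\sigma)-\cN(\sigma_0)\geq\Xi(A(\sigma))-\Xi(A(\sigma_0)),
\end{equation}
with equality under the hypotheses of Proposition \ref{propred}(b).

The number $\Xi(A(\sigma))$ counts the eigenvalues of $S(i\sigma)$ in $(-\infty,0]$. Translating the scatterer by $x_0$ conjugates $S(i\sigma)$ by the multiplication operator $e^{\sigma x_0\cdot\omega}$. So both sides of \eqref{NXi} are independent of the choice of origin.

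Since $B_K(\sigma)$ commutes with $J$, the index $\Xi(B_K(\sigma))$ is one of the numbers $n_K^\pm(\sigma)$. Place the origin so that $K_1\subset\cO$. Then Lemma \ref{lemind}(i) and Propositions \ref{propred}(a) and \ref{propB} yield
$$\Xi(A(\sigma))\geq\big(t^d\gC(K_1)+o(1)\big)\sigma^d\quad\text{for every }t\in(0,1).$$
In the same way, with the origin placed so that $\cO\subset K_2$,
$$\Xi(A(\sigma))\leq\big(t'^{\,d}\gC(K_2)+o(1)\big)\sigma^d\quad\text{for every }t'>1.$$
With \eqref{NXi} this proves Theorem \ref{thm3}. For an admissible potential both estimates hold with $K_1=K_2=K$, which proves Theorem \ref{thm2}. Finally, a symmetric body is an obstacle and is star-shaped with respect to $B(0,a)$, so Theorem \ref{thm1} follows from Theorem \ref{thm3}.\qed

\subsection{Proof of Proposition \ref{propC}}
Part (i) follows from Proposition \ref{propB}, because $B_K(\sigma)$ increases with $K$ and $B_{tK}(\sigma)=B_K(t\sigma)$.

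For (ii) we have $H=a\cosh s$. Let $s_0$ be the point where $s/\cosh s$ equals $\gamma_0$. The function $as/\gamma_0$ is a competitor in \eqref{defpsi}, by \eqref{spsh}. By \eqref{three} with $r=s_0$, it dominates every competitor on $D_{s_0}$. So $\psi_K=as/\gamma_0$ near $\Sp$. Off $\Sp$, the psh function $s$ is smooth and is harmonic along a complex curve through each point, so $(dd^cs)^d$ is carried by $\Sp$. Since $s-\ln|\zeta|$ is bounded, its total mass is the degree of the quadric, namely $2$. This gives (ii).

For (iii) we have $H=|\Re\zeta_1|+\rho\cosh s$. Put $\beta=1/(10\ln(2/\rho))\leq1/10$, and let $\alpha>0$ be a small absolute constant. Consider the functions
$$F(\zeta)=\sum_{0\leq l\leq\beta k}\ \sum_{(1-\alpha)k\leq j\leq k}c_{jl}\,(\zeta_2+i\zeta_3)^le^{j\zeta_1},\qquad c_*:=\max|c_{jl}|.$$
We have $|\zeta_2+i\zeta_3|\leq e^s$ and $\beta s-\rho\cosh s\leq\beta\ln(2/\rho)$. Hence $\|F\|_k\leq k^2e^{k/10}c_*$.

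In $L^2(\Sp)$ the terms with different $l$ are orthogonal. On the band $1/2\leq\omega_1\leq3/4$ we have $|\omega_2+i\omega_3|\geq1/2$. For fixed $l$, the sum over $j$ is $e^{j_0\omega_1}$, with $j_0\geq(1-\alpha)k$, times a polynomial in $e^{\omega_1}$ of degree at most $\alpha k$. The coefficients of a polynomial of degree $N$ are at most $C_0^{N+1}$ times its $L^2$ norm on a fixed interval. So, for $\alpha$ small and $k$ large,
$$\|F\|_{L^2(\Sp)}\geq c\,2^{-k/10}e^{(1-\alpha)k/2}C_0^{-\alpha k}c_*\geq e^{k/4}c_*.$$
Thus \eqref{transfer} holds on a space of dimension at least $\alpha\beta k^2$, and
$$(n_{K_\rho}^++n_{K_\rho}^-)((1+3\varepsilon)k)\geq\alpha\beta k^2.$$
Proposition \ref{propB} gives $2\gC(K_\rho)\geq\alpha\beta$ in the limit $R\to\infty$.\qed

\section{Appendix: the index and the encirclement estimates}

\subsection{A monotone index}
Let $J$ be a self-adjoint unitary operator and let $A\geq0$ be of trace class. Denote by $\mu_1(A)\geq\mu_2(A)\geq\dots$ the positive eigenvalues of $-A^{1/2}JA^{1/2}$, completed by zeros, and set
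$$\Xi(A):=\#\{j:\ \mu_j(A)\geq1\}.$$
This is the number of eigenvalues of $J+tA$ which reach $0$ as $t$ increases from $0$ to $1$. It plays the role of the index of a pair of projections in \cite{BM}. The comparison argument below goes back to \cite{LP}.

\begin{lemma}\label{lemind}
{\rm(i)} If $0\leq A\leq\widetilde A$, then $\mu_j(A)\leq\mu_j(\widetilde A)$ for all $j$, and so $\Xi(A)\leq\Xi(\widetilde A)$.

{\rm(ii)} Let $A(\sigma)\geq0$ be real analytic in trace norm for $\sigma\geq\sigma_0$. The number of zeros of $\det(I+JA(\cdot))$ in $(\sigma_0,\sigma]$, counted with multiplicity, is at least $\Xi(A(\sigma))-\Xi(A(\sigma_0))$. If \eqref{mono} holds, the two numbers are equal.
\end{lemma}

\begin{proof}
(i) There is a contraction $L$ with $A^{1/2}=L\widetilde A^{1/2}$. Hence $A^{1/2}JA^{1/2}=L\widetilde A^{1/2}J\widetilde A^{1/2}L^*$, and the min-max principle applies.

(ii) Let $m(\tau)=\dim\ker(J+A(\tau))$. This is the number of indices $j$ with $\mu_j(A(\tau))=1$. The functions $\mu_j(A(\cdot))$ are continuous, so
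$$\sum_{\sigma_0<\tau\leq\sigma}m(\tau)\geq\Xi(A(\sigma))-\Xi(A(\sigma_0)).$$
Under \eqref{mono}, part (i) shows that they are strictly increasing where they are positive. Then equality holds.

Fix $\tau>\sigma_0$ and let $\pi$ be the orthogonal projection onto $\ker(J+A(\tau))$. Near $\tau$,
$$J+A(\sigma)=Z(\sigma)\big(I-\pi+(\sigma-\tau)\pi\big),\qquad Z(\tau)=J+A(\tau)+A'(\tau)\pi,$$
where $Z-J$ is analytic in trace norm. Thus
$$\det(I+JA(\sigma))=(\sigma-\tau)^{m(\tau)}\det(JZ(\sigma)).$$
It remains to show that $Z(\tau)$ is injective when \eqref{mono} holds. Let $Z(\tau)g=0$ and $f=\pi g$. The scalar product with $f$ gives $\alpha'(\tau)=0$, where $\alpha(\sigma)=\langle A(\sigma)f,f\rangle$. As $\alpha$ is non-decreasing, we also have $\alpha''(\tau)=0$, so $\alpha(\tau+h)=\alpha(\tau)+O(h^3)$. By \eqref{mono} this forces $\alpha(\tau)=0$. Then $Jf=-A(\tau)f=0$, that is, $f=0$. Consequently $(J+A(\tau))g=0$ and $g=\pi g=0$.
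\end{proof}

\subsection{Encirclement}
In \cite{BM,PR}, encircled terms are small on a subspace of finite codimension. Here the large parameter makes them small on all solutions.

\begin{lemma}\label{lemenc}
Let $V\in L^\infty(\R^n)$ be real, let $\sigma>0$ satisfy $\sigma^2\geq2\|V\|_\infty$, and let $u\in H^1_{\rm loc}(\R^n)$ solve $\Delta u=(\sigma^2+V)u$.

{\rm(i)} For every real, compactly supported Lipschitz function $\chi$,
$$\int_{\{\chi=1\}}\big(|\nabla u|^2+\sigma^2|u|^2\big)\leq2\int|\nabla\chi|^2|u|^2.$$

{\rm(ii)} For every bounded convex set $G$ with non-empty interior,
$$\sigma\int_G|u|^2\leq\int_{\partial G}|u|^2.$$
\end{lemma}

\begin{proof}
Part (i) is Caccioppoli's inequality. Testing the equation with $\chi^2\overline u$ gives
$$\int\big(|\nabla(\chi u)|^2+(\sigma^2+V)|\chi u|^2\big)=\int|\nabla\chi|^2|u|^2.$$

For (ii), note that $u\in W^{2,r}_{\rm loc}$ for all finite $r$, so $u\in C^1$, and that $\Delta|u|^2\geq\sigma^2|u|^2$. By approximation we may assume that $\partial G$ is smooth. Let $\phi$ solve $(\sigma^2-\Delta)\phi=1$ in $G$, with $\phi=0$ on $\partial G$. If $\ell$ is the distance to a tangent hyperplane of $G$, the maximum principle gives $0\leq\phi\leq\sigma^{-2}(1-e^{-\sigma\ell})$. Hence $|\partial_\nu\phi|\leq1/\sigma$ on $\partial G$, and Green's formula yields
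$$\int_G|u|^2=\int_G\phi\,(\sigma^2-\Delta)|u|^2-\int_{\partial G}|u|^2\partial_\nu\phi\leq\frac1\sigma\int_{\partial G}|u|^2 .$$
\end{proof}

\end{document}
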